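\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\Neu}{\mathrm{Neu}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The surface energy of the dilute Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground state of a dilute Bose gas in a large container, at fixed chemical potential. We prove that a hard wall raises the energy by $\frac83\sqrt{\pi\fa}\,\rho^{3/2}$ per unit area, to leading order in the gas parameter $\rho\fa^3$, and that the density heals from the wall as predicted by Gross--Pitaevskii theory. A Neumann wall has no energy of this order. Our estimates are uniform in the volume, so they hold in the thermodynamic limit. The results on the energy include hard spheres.
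\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $\Omega\subset\R^3$ be bounded and open. The Hamiltonian of $N$ bosons in $\Omega$ is
\begin{equation}\label{eq:H}
H_N=-\sum_{i=1}^N\Delta_i+\sum_{1\le i<j\le N}V(x_i-x_j).
\end{equation}
We define it as a quadratic form on the permutation symmetric functions in $L^2(\Omega^N)$, with either Dirichlet or Neumann boundary conditions. The potential $V:\R^3\to[0,\infty]$ is measurable, radial and of compact support, and it may have a hard core. Its scattering length $\fa$ is given by
\begin{equation}\label{eq:a}
8\pi\fa=\inf\Big\{\int_{\R^3}\big(2|\nabla f|^2+V|f|^2\big):\ f(x)\to1\text{ as }|x|\to\infty\Big\}.
\end{equation}
We assume $\fa>0$, and we fix $\kappa\geq1$ such that $V(x)=0$ for $|x|>\kappa\fa$.

For $\#\in\{\Dir,\Neu\}$ let $E^\#(N,\Omega)$ be the lowest energy of \eqref{eq:H}, with $E^\#(0,\Omega)=0$. At chemical potential $\mu>0$, the ground state energy and the pressure are
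\begin{equation}\label{eq:G}
G^\#(\mu,\Omega)=\min_{N\ge0}\big(E^\#(N,\Omega)-\mu N\big),\qquad
p(\mu)=-\lim_{s\to\infty}\frac{G^\#(\mu,s\Omega)}{|s\Omega|}.
\end{equation}
For smooth $\Omega$ the limit exists and depends neither on $\Omega$ nor on $\#$. This is classical, and in the dilute regime it also follows from our proof. Much is known about $p(\mu)$, or equivalently about the energy density, when $\mu\fa^2$ is small. By \cite{Dy,LY}, the gas has to leading order the density
\[
\rho=\frac{\mu}{8\pi\fa}
\]
and the pressure $4\pi\fa\rho^2$. The Lee--Huang--Yang correction was established in \cite{YY,FS1,FS2,BCS}, and the upper bound for hard spheres and general potentials recently in \cite{BBCOS1,BBCOS2}. An upper bound to third order is proved in \cite{BOSS}.

This paper concerns the next term in the expansion for large \emph{volume}, the one proportional to the area of the wall. Its prediction goes back to Ginzburg and Pitaevskii \cite{GP} and Gross \cite{Gr}; see also \cite[Chapter 6]{PS}. Near a hard wall the condensate wave function, as a function of the distance $t$ to the wall, should minimize
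\[
\int_0^\infty\big(|u'|^2+4\pi\fa(|u|^2-\rho)^2\big)\,dt,\qquad u(0)=0.
\]
The minimizer is $\sqrt\rho\,\tanh(t\sqrt{\mu/2})$. It varies on the healing length $\mu^{-1/2}$, and its energy is
\begin{equation}\label{eq:sigma}
\sigma=\frac{2\sqrt2}{3}\,\frac{\mu^{3/2}}{8\pi\fa}=\frac83\sqrt{\pi\fa}\,\rho^{3/2}.
\end{equation}
One therefore expects that $G^\Dir(\mu,\Omega)\approx-p(\mu)|\Omega|+\sigma|\partial\Omega|$ for large $\Omega$.

Gross--Pitaevskii theory has been derived from \eqref{eq:H} for systems whose size is comparable to the healing length \cite{LSY,LS1,LS2}, and in that regime the next order is known as well \cite{BBCS}. Larger systems are usually cut into cells, which are treated separately \cite{LY,BS,HHNST}. This produces an error proportional to the volume, and at fixed density such an error eventually hides the surface term. For instance, the Lee--Huang--Yang term itself exceeds $\sigma|\partial\Omega|$ once the size of the container is much larger than $(\rho\fa^2)^{-1}$. No finite number of further terms in the expansion of $p(\mu)$ removes this difficulty. The recent results on condensation in large boxes \cite{J} and in the thermodynamic limit \cite{O1,O2} concern the bulk of the gas. For the wall, the usual passage from periodic to Dirichlet boxes (see \cite[Proposition 1.2]{BCS}) costs an energy of order $\sigma$ per unit area, with a constant that is not sharp. To our knowledge, neither \eqref{eq:sigma} nor the density profile has been derived in the thermodynamic limit.

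\medskip

We prove both. We call an open set with smooth boundary \emph{$L$-regular} if each boundary point is touched by two open balls of radius $L$, one inside the set and one outside.

\begin{theorem}\label{thm:main}
There are constants $c,C>0$, depending only on $\kappa$, with the following property. Let $\mu>0$, let $\Omega$ be bounded and $L$-regular, and assume that
\[
\eps:=(\mu\fa^2)^{1/64}+(L\sqrt\mu)^{-1}\le c .
\]
Then
\begin{equation}\label{eq:mainD}
\Big|G^\Dir(\mu,\Omega)+p(\mu)|\Omega|-\sigma|\partial\Omega|\Big|\le C\eps^{1/8}\sigma|\partial\Omega|
\end{equation}
and
\begin{equation}\label{eq:mainN}
-C\eps^{1/8}\sigma|\partial\Omega|\le G^\Neu(\mu,\Omega)+p(\mu)|\Omega|\le0 .
\end{equation}

Suppose in addition that $V$ is bounded. Let $\rho_\Psi$ be the one-particle density of a Dirichlet ground state $\Psi$ whose particle number attains the minimum in \eqref{eq:G}. With $t(x)=\dist(x,\partial\Omega)$,
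\begin{equation}\label{eq:mainP}
\int_{\{x\in\Omega:\ t(x)\sqrt\mu\,\le\,1/(16\eps)\}}\Big|\frac{\rho_\Psi(x)}{\rho}-\tanh^2\Big(t(x)\sqrt{\mu/2}\Big)\Big|^2dx\le C\eps\,\frac{|\partial\Omega|}{\sqrt\mu}.
\end{equation}
\end{theorem}

\noindent\textit{Remarks.}
\begin{enumerate}
\item In \eqref{eq:mainD} and \eqref{eq:mainN}, $p(\mu)$ is the exact pressure. No error term contains $|\Omega|$, and there is no upper bound on the size of $\Omega$.
\item Estimate \eqref{eq:mainN} says that Neumann bracketing loses only $o(\sigma)$ per unit area of the cut. The logarithmic boundary effect noticed in \cite{BS} is smaller than our error. We have not optimized the exponents.
\end{enumerate}

The proof has points in common with the work of Boccato and Seiringer \cite{BS}. They describe pair correlations through the two-body problem with Neumann boundary conditions. This lets them analyze a Neumann cell of the size of the healing length, and then reach the thermodynamic limit by bracketing. We use related tools, but we apply them locally and to the exact ground state of the large system, so that the bulk energy never has to be computed.

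First, the two-body Neumann energy and bracketing give pointwise bounds on the correlation functions, uniformly in the volume. Next we add one particle near the wall, or remove one, together with its correlations with the other particles. These correlations are described by a Neumann solution of the two-body equation. Since neither operation can lower the energy, we obtain two opposite inequalities, and together they determine the density. They hold for a wall of any strength $\lambda$, from $\lambda=0$ (Neumann) to $\lambda=\infty$ (Dirichlet). Integrating over $\lambda$ gives the energy of the wall.

Several ingredients have earlier sources. Differential inequalities for densities go back to \cite{HO}, and were used for the two-particle density of a spin system in \cite{CGS}. Bounds on a Bose ground state obtained by comparing different particle numbers appear in \cite{LS2}. Our correlation factor is a variant of the Neumann solution on a ball used in \cite{ESY}, and our trial state with one more particle is in the spirit of \cite{Dy}. The way we combine the two inequalities is modelled on the uniqueness proof of \cite{BO}. The averaging that gives the upper bound in \eqref{eq:mainN} is a many-body analogue of \cite{K}.

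We can now take the thermodynamic limit before the dilute limit.

\begin{cor}\label{cor:TL}
Let $\Omega$ be a cube, or a bounded open set with smooth boundary. If $\rho\fa^3$ is small enough, depending only on $\kappa$, then
\[
\limsup_{s\to\infty}\left|\frac{G^\Dir(\mu,s\Omega)+p(\mu)|s\Omega|}{|\partial(s\Omega)|}-\frac83\sqrt{\pi\fa}\,\rho^{3/2}\right|\le C\sqrt{\fa}\,\rho^{3/2}(\rho\fa^3)^{1/512},
\]
where $C$ depends only on $\kappa$.
\end{cor}

\noindent\textit{Remarks.}
\begin{enumerate}
\item We do not prove that the quotient converges at fixed $\mu$. The corollary determines all its limit points to leading order.
\item For a prescribed particle number, $E^\Dir(N,\Omega)\ge G^\Dir(\mu,\Omega)+\mu N$, with equality if $N$ is optimal for $\mu$. We do not claim a matching upper bound for the other values of $N$.
\end{enumerate}

Section \ref{sec:wall} introduces the Hamiltonians with a wall of variable strength and states the main estimate on their ground states, which is proved in Section \ref{sec:analysis}. Theorem \ref{thm:main} and Corollary \ref{cor:TL} are deduced in Section \ref{sec:proofs}. The facts we need about the two-body problem are proved in Appendix \ref{app}.

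\section{Hamiltonians with a wall}\label{sec:wall}

We measure lengths in units of $\mu^{-1/2}$ and energies in units of $\mu$, and keep the symbols $V$, $L$, $\sigma$ for the rescaled quantities. Then $\mu=1$, the scattering length is $a=\fa\sqrt\mu$, the potential vanishes for $|x|>\kappa a$, and
\[
\sigma=\frac{2\sqrt2}{3}\,\frac1{8\pi a},\qquad \eps=a^{1/32}+L^{-1}.
\]
Until the last step of the proof of Theorem \ref{thm:main} we assume that $V$ is bounded. The constants $c,C$ depend only on $\kappa$, and in particular not on $\sup V$. We always take $\eps$ sufficiently small, depending on $\kappa$. We shall use the lengths
\begin{equation}\label{eq:scales}
r=a^{1/8},\qquad \ell=r^2,\qquad M=\frac1{8\eps},
\end{equation}
which satisfy $r\le\eps^4$, $a=\ell^4$ and $M\le L/8$.

Let $\T$ be a flat cubic torus of side larger than $4L$. The interaction is evaluated at the distance on $\T$. We treat two situations together, each with a domain $\Lambda$, a wall $\Gamma$ and a measure $\nu$ on $\Gamma$:
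\begin{enumerate}
\item[(a)] $\Lambda\subset\T$ is $L$-regular, $\Gamma=\partial\Lambda$, and $\nu$ is the surface measure;
\item[(b)] $\Lambda=\T$, $\Gamma$ is the boundary of an $L$-regular set, and $\nu$ is twice the surface measure.
\end{enumerate}
The factor two in (b) counts the two sides of the wall. Let $t(x)=\dist(x,\Gamma)$. On $\{0<t<L/2\}$ this function is smooth, $|\nabla t|=1$ and $|\Delta t|\le4/L$, and the Jacobian of normal coordinates lies between $1/4$ and $4$. Hence $|\{t\le s\}|\le Cs|\Gamma|$ for $s\le L/2$. Spatial integrals are over $\Lambda$ unless we indicate otherwise.

For $\lambda\in[0,\infty)$ and $\psi\in H^1(\Lambda^N)$ we define
\begin{equation}\label{eq:form}
q_N(\psi)=\int_{\Lambda^N}\Big(|\nabla\psi|^2+\sum_{i<j}V(x_i-x_j)|\psi|^2\Big)+\lambda\sum_{j=1}^N\int|\psi|^2\,d\nu(x_j)\prod_{i\ne j}dx_i .
\end{equation}
For $\lambda=\infty$ we require instead that $\psi$ vanishes whenever some $x_j$ lies on $\Gamma$, and all terms of the form $\lambda\int\cdots d\nu$ are read as zero. In case (a), $\lambda=0$ is the Neumann problem and $\lambda=\infty$ is the Dirichlet problem.

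Let $E_N$ be the minimum of $q_N$ over normalized functions, with no symmetry imposed. If $\psi$ is a minimizer, so is the square root of the symmetrization of $|\psi|^2$, by the convexity inequality for gradients \cite[Theorem 7.8]{LL}. Thus $E_N$ is also the bosonic ground state energy. We set
\[
G(\lambda)=\min_{N\ge0}\,(E_N-N).
\]
Lemma \ref{lm:cells} below shows that this minimum is attained. By a \emph{ground state} we mean a normalized, symmetric, nonnegative minimizer $\Psi$ of $q_N$, for an optimal $N$. The optimality of $N$ gives
\begin{equation}\label{eq:chem}
E_{N-k}\ge E_N-k\quad(1\le k\le N),\qquad E_{N+1}\ge E_N+1 .
\end{equation}

We next collect what we need about two particles. Fix a smooth radial function $\theta\ge0$, supported in the unit ball and of integral one. Write $\theta_s=s^{-3}\theta(\cdot/s)$ and $w=\theta_{\ell/2}*\theta_{\ell/2}$.

\begin{prop}\label{prop:two}
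\begin{enumerate}
\item[i)] If $Q$ is a cube of side $s\ge8\kappa a$ and $\psi\in H^1(Q\times Q)$, then
\[
\int_{Q\times Q}\big(|\nabla_x\psi|^2+|\nabla_y\psi|^2+V(x-y)|\psi|^2\big)\ge\frac{a}{9s^3}\int_{Q\times Q}|\psi|^2 .
\]
\item[ii)] There is a radial function $f\in W^{2,\infty}(\R^3)$, with $0\le f\le1$ and $f(x)=1$ for $|x|\ge\ell$, such that
\begin{equation}\label{eq:f}
(-2\Delta+V)f=8\pi a\,W,\qquad 0\le W\le C\ell^{-3},\qquad\|W-w\|_1\le C\ell .
\end{equation}
Moreover,
\begin{equation}\label{eq:fbounds}
\|\nabla f\|_1\le Ca\ell,\qquad\|1-f\|_1\le Ca\ell^2,\qquad\int_{\R^3}\big(2|\nabla f|^2+Vf^2\big)\le8\pi a(1+C\ell).
\end{equation}
\end{enumerate}
\end{prop}

Part i) is a weak form of the estimate on the two-body Neumann energy in \cite[Proposition 2.1]{BS}, with a constant that is uniform in $V$. In part ii), $f$ satisfies the Neumann condition on the sphere $|x|=\ell$. The proof is in Appendix \ref{app}.

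The Gross--Pitaevskii profile of a wall of strength $\lambda$ is the function $\ph=\ph_\lambda$ on $[0,\infty)$ determined by
\begin{equation}\label{eq:phi}
\sqrt2\,\ph'=1-\ph^2,\qquad 1-\ph(0)^2=\sqrt2\,\lambda\,\ph(0),\qquad 0\le\ph(0)\le1 .
\end{equation}
Thus $\ph_0=1$ and $\ph_\infty(t)=\tanh(t/\sqrt2)$, and the other profiles are translates of $\ph_\infty$. We have $\ph''=(\ph^2-1)\ph$ and
\begin{equation}\label{eq:phibounds}
\ph(0)\le\lambda^{-1},\qquad \ph(t)\ge c\min\{1,\lambda^{-1}+t\}.
\end{equation}
The logarithmic derivative $\beta=\ph'/\ph$ satisfies
\begin{equation}\label{eq:beta}
\beta'+\beta^2=\ph^2-1,\qquad\beta(0)=\lambda,\qquad0\le\beta(t)\le1/t .
\end{equation}
We regard $\ph$, $\beta$ and other functions of $t$ as functions on $\T$, through $t=t(x)$. The following proposition is our main estimate. It is proved at the end of Section \ref{sec:analysis}.

\begin{prop}\label{prop:profile}
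Let $\lambda\in[0,\infty]$, let $\Psi$ be a ground state with one-particle density $\rho_\Psi$, and let $n=8\pi a\rho_\Psi$. In both cases (a) and (b),
\begin{equation}\label{eq:apriori}
n\le C\ph^2,\qquad\int_{t\le1}|\nabla n|^2\le C|\Gamma|,
\end{equation}
and
\begin{equation}\label{eq:profile}
\int_{t\le M/2}(n-\ph^2)^2\le C\eps|\Gamma| .
\end{equation}
\end{prop}

\section{Analysis of the ground state}\label{sec:analysis}

In Subsections \ref{sec:cells} and \ref{sec:corr} we bound the correlation functions of a ground state. In Subsections \ref{sec:add} and \ref{sec:remove} we derive the two inequalities that come from adding and from removing a particle. We combine them in Subsection \ref{sec:profile}.

\subsection{Neumann cells}\label{sec:cells}

\begin{lemma}\label{lm:cells}
Let $K\ge1$, and let $a$ be small enough, depending on $K$ and $\kappa$. Let $\chi$ be a positive Lipschitz function on $\T$ with $|\nabla\chi|\le2\chi$. For every $m$ and every $\psi\in H^1(\Lambda^m)$,
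\[
K\sum_{j=1}^m\int\chi(y_j)|\psi|^2\le\sum_{j=1}^m\int\chi(y_j)\Big(|\nabla_j\psi|^2+\frac12\sum_{l\ne j}V(y_j-y_l)|\psi|^2\Big)+\frac{C_K}{a}\|\psi\|^2\int_\Lambda\chi .
\]
\end{lemma}

\begin{proof}
Call the left side $KI$ and the first sum on the right side $\cE$. Divide $\T$ into equal cubes of side $s$, with $16K\le a/(9s^3)\le128K$. For small $a$ we have $s\ge8\kappa a$, and $\chi$ varies by at most a factor two on each cube. Let $\Lambda_0$ be the union of the cubes contained in $\Lambda$, and let $I_0$ be the part of $I$ in which $y_j\in\Lambda_0$.

Decompose $\Lambda^m$ according to the cubes in which the particles lie. If a cube $Q\subset\Lambda$ contains $m_Q$ particles, we group them into $\lfloor m_Q/2\rfloor$ disjoint pairs and drop all other interactions. By Proposition \ref{prop:two} i), their Neumann energy is at least $8K(m_Q-1)$. Therefore
\[
\cE\ge8K\sum_{Q\subset\Lambda}\big(\min_Q\chi\big)\int(m_Q-1)|\psi|^2\ge4KI_0-8Ks^{-3}\|\psi\|^2\int_\Lambda\chi .
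\]
In case (b), $I=I_0$. In case (a), $\Lambda\setminus\Lambda_0\subset\{t\le2s\}$ up to a null set. Integration along normals gives $\int_{t\le2s}h\le Cs\int_{t\le1}(h+|\nabla h|)$ for $0\le h\in W^{1,1}(\Lambda)$. We apply this to $\chi$ times the density of $\psi$, and find $I-I_0\le Cs(I+\cE)$. For small $a$ we have $Cs\le1/(4K)$, and so
\[
\frac34\,I\le\frac{\cE}{2K}+2s^{-3}\|\psi\|^2\int_\Lambda\chi .
\]
Since $s^{-3}\le CK/a$, the claim follows.
\end{proof}

With $\chi=1$ and $K=2$ we obtain $E_N\ge2N-C|\Lambda|/a$. Hence
\begin{equation}\label{eq:stab}
-C|\Lambda|/a\le G(\lambda)\le0,\qquad\text{and every optimal $N$ satisfies }N\le C|\Lambda|/a .
\end{equation}

\subsection{Correlation functions}\label{sec:corr}

For the rest of this section we fix $\lambda$ and a ground state $\Psi$. All functions are real. For a symmetric function $\psi$ of $m$ particles we write $\psi[y]=(8\pi am)^{1/2}\psi(y,\cdot)$, with $\psi[y]=0$ if $m=0$. Then
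\begin{equation}\label{eq:sum}
\Big\langle\psi,\sum_jh(y_j)\,\psi'\Big\rangle=\frac1{8\pi a}\int h(y)\big\langle\psi[y],\psi'[y]\big\rangle\,dy ,
\end{equation}
and sums over pairs $j\ne l$ are computed by applying this formula twice. We define
\[
\Phi_k(x_1,\dots,x_k)=\Psi[x_1]\cdots[x_k],\qquad n_k=\|\Phi_k\|^2,\qquad\Phi=\Phi_1 .
\]
Here and below, norms and scalar products of such vector-valued functions refer to the remaining particles. Thus $n_0=1$, $n_1=n$, and $n_k$ is $(8\pi a)^k$ times the $k$-point correlation function.

\begin{lemma}\label{lm:remove}
Let $k\ge1$, and let $\chi\ge0$ be a bounded function in $H^1(\Lambda^k)$ with $\int|\nabla\chi|^2n_k<\infty$. With $X=(x_1,\dots,x_k)$,
\begin{multline}\label{eq:R}
\int\chi\Big(\|\nabla\Phi_k\|^2+\frac1{8\pi a}\int V(x_1-y)\,n_{k+1}(X,y)\,dy\Big)dX+\frac12\int\nabla\chi\cdot\nabla n_k\\
+\lambda\int\chi\,n_k\,d\nu(x_1)\,dx_2\cdots dx_k\le k\int\chi\,n_k .
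\end{multline}
\end{lemma}

\begin{proof}
We may assume $k\le N$. Test the eigenvalue equation for $\Psi$ with $\chi(X)\Psi$. The terms of \eqref{eq:form} that involve only the last $N-k$ particles contribute
\[
\int\chi(X)\,q_{N-k}\big(\Psi(X,\cdot)\big)\,dX\ge(E_N-k)\int\chi\Psi^2,
\]
by \eqref{eq:chem}. Of the other terms we keep the kinetic energy, the wall term of the first particle, and the interaction of the first particle with the last $N-k$. The rest is nonnegative. Multiplication by $(8\pi a)^kN!/(N-k)!$ gives \eqref{eq:R}.
\end{proof}

\begin{lemma}\label{lm:bounds}
We have $n_k\le C$ for $k\le3$, and $n\le C\ph^2$. Moreover, for $1\le s\le2M$ and $z\in\Lambda$,
\begin{equation}\label{eq:kin}
\int_{t\le s}\|\nabla\Phi\|^2\le Cs|\Gamma|,\qquad\int_{(B_{2r}(z)\cap\Lambda)^2}\|\nabla\Phi_2\|^2\le Cr^4 .
\end{equation}
\end{lemma}

\begin{proof}
Take $\chi=g^2$ in \eqref{eq:R}, with $g$ Lipschitz. Since $|\nabla n_k|\le2\|\Phi_k\|\|\nabla\Phi_k\|$, the Cauchy--Schwarz inequality gives
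\begin{equation}\label{eq:cacc}
\int g^2\Big(\|\nabla\Phi_k\|^2+\frac1{8\pi a}\int V(x_1-y)\,n_{k+1}(X,y)\,dy\Big)dX\le\int\big(4|\nabla g|^2+2kg^2\big)n_k .
\end{equation}

\emph{Local averages.} Fix $z_1,z_2,z_3\in\Lambda$, and let $g_k(X)=\prod_{i\le k}e^{-|x_i-z_i|}$ and $I_k=\int g_k^2n_k$. For $g=g_k$, the right side of \eqref{eq:cacc} is at most $6kI_k$. For fixed $x_2,\dots,x_k$ we apply Lemma \ref{lm:cells} to $\psi=\Phi_{k-1}(x_2,\dots,x_k)$, with $\chi=e^{-2|\cdot-z_1|}$ and $K=6k+1$. We multiply by $8\pi a\prod_{i\ge2}e^{-2|x_i-z_i|}$, integrate, and use \eqref{eq:sum} and \eqref{eq:cacc}. The result is
\[
(6k+1)I_k\le6kI_k+C\sup I_{k-1},
\]
where the supremum is over the points $z_i$. Since $I_0=1$, we conclude that $I_k\le C$ for $k\le3$.

\emph{Pointwise bounds.} The function $u_k=\sqrt{n_k}$ lies in $H^1(\Lambda^k)$, and $|\nabla u_k|\le\|\nabla\Phi_k\|$. Let $\zeta\ge0$ be Lipschitz and $\delta>0$. The function $\chi=\zeta/(u_k+\delta)$ is admissible in \eqref{eq:R}, and
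\[
\chi\|\nabla\Phi_k\|^2+\frac12\nabla\chi\cdot\nabla n_k\ge\frac{u_k}{u_k+\delta}\,\nabla\zeta\cdot\nabla u_k .
\]
Letting $\delta\to0$ we find
\begin{equation}\label{eq:sub}
\int\nabla\zeta\cdot\nabla u_k+\lambda\int\zeta u_k\,d\nu(x_1)\,dx_2\cdots dx_k\le k\int\zeta u_k .
\end{equation}
By density this holds for all $0\le\zeta\in H^1(\Lambda^k)$. In particular $-\Delta u_k\le ku_k$, and the test functions need not vanish on the boundary.

We now use the local boundedness of subsolutions \cite[Theorem 8.17]{GT}. It states that a nonnegative $H^1$ subsolution in a ball, for a uniformly elliptic operator in divergence form with bounded coefficients, is bounded on the concentric ball of half the radius by a constant times its $L^2$ norm. The constant depends only on the dimension, the radius and the bounds on the coefficients. Near the boundary of $\Lambda^k$ we first flatten $\partial\Lambda$ in each variable concerned and reflect evenly. This preserves the subsolution property, and the charts are uniformly bi-Lipschitz because $L\ge1$. Hence $I_k\le C$ implies $n_k\le C$.

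\emph{Decay at the wall.} For $\lambda=0$ we have $\ph=1$, so let $\lambda>0$. Put $C_1=6\sup u_1$ and $b=C_1(\lambda^{-1}+t-t^2)$. On $\{0<t<1/4\}$ we have $-\Delta b\ge C_1\ge u_1$, and $b\ge u_1$ for $t=1/4$. If $\lambda<\infty$, then also $\partial_tb=\lambda b$ on $\Gamma$. Let $\zeta=(u_1-b)_+$ on $\{t<1/4\}$ and $\zeta=0$ elsewhere; for $\lambda=\infty$ this function vanishes on $\Gamma$. We insert $\zeta$ in \eqref{eq:sub} and subtract the corresponding inequality for $b$. This gives $\int|\nabla\zeta|^2\le0$, so $\zeta=0$. Thus $u_1\le C\min\{1,\lambda^{-1}+t\}$, and $n\le C\ph^2$ by \eqref{eq:phibounds}.

Finally, \eqref{eq:kin} follows from \eqref{eq:cacc} and $n_k\le C$. For the first bound we take a cutoff $g$ supported in $\{t\le s+1\}$. For the second we take one supported in $B_{3r}(z)^2$, with $|\nabla g|\le C/r$.
\end{proof}

\subsection{Adding a particle}\label{sec:add}

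The correlations of a particle at $x$ with particles at $Y=(y_1,y_2,\dots)$ will be described by
\[
J(x,Y)=\prod_jf_j,\qquad f_j=f(x-y_j),
\]
with $f$ from Proposition \ref{prop:two}. We write $J^{j}$ and $J^{jl}$ for the products with the indicated factors left out. Note that $0\le1-J\le\sum_j(1-f_j)$. We also fix a smooth function $\eta$ of $t$, with $0\le\eta\le1$, such that $\eta=1$ for $t\le M/2$, $\eta=0$ for $t\ge M$, $|\eta'|\le C\eps$ and $|\eta''|\le C\eps^2$.

\begin{prop}\label{prop:add}
We have
\begin{equation}\label{eq:add}
\int\eta^2\ph^2(n-\ph^2)\ge-C\eps|\Gamma| .
\end{equation}
\end{prop}

\begin{proof}
Let $g=\eta\ph$, so that $0\le g\le1$ and $|\nabla g|\le C$ on $\T$. Consider the $(N+1)$-particle function $\psi(x,Y)=g(x)J(x,Y)\Psi(Y)$. The eigenvalue equation gives $q_N(h\Psi)=E_N\|h\Psi\|^2+\int|\nabla h|^2\Psi^2$ for Lipschitz $h$. We use this with $h=J(x,\cdot)$. Since $q_{N+1}(\psi)\ge(E_N+1)\|\psi\|^2$ by \eqref{eq:chem}, we get
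\[
\|\psi\|^2\le\int\Psi^2\Big(|\nabla_x(gJ)|^2+g^2|\nabla_YJ|^2+g^2J^2\sum_jV(x-y_j)\Big)\,dx\,dY+\lambda\int g^2d\nu .
\]
Because $0\le f\le1$, the expression in parentheses is at most
\[
|\nabla g|^2+2g|\nabla g|\sum_j|\nabla f_j|+g^2\sum_{j\ne l}|\nabla f_j||\nabla f_l|+g^2\sum_j\big(2|\nabla f|^2+Vf^2\big)(x-y_j).
\]
By \eqref{eq:sum}, \eqref{eq:fbounds} and $n,n_2\le C$, the second and third terms have expectation at most $C\ell$ for each $x$, and they vanish if $t(x)>M$. The last term contributes at most $\int n\,(F*g^2)$, where $F=(8\pi a)^{-1}(2|\nabla f|^2+Vf^2)$. The function $F$ is supported in $\{|x|\le\ell\}$ and has integral at most $1+C\ell$. Hence this contribution is at most $\int ng^2+C\ell M|\Gamma|$. Finally, $J^2\ge1-2\sum_j(1-f_j)$ gives $\|\psi\|^2\ge(1-C\ell^2)\int g^2$. Altogether,
\begin{equation}\label{eq:add2}
\int|\nabla g|^2+\lambda\int g^2d\nu+\int(n-1)g^2\ge-C\ell M|\Gamma| .
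\end{equation}

We now write $|\nabla g|^2=|\nabla\eta|^2\ph^2+\nabla(\eta^2\ph)\cdot\nabla\ph$ and integrate by parts. The boundary term cancels the wall term, since $\ph'(0)=\lambda\ph(0)$. For $\lambda=\infty$ both vanish. We obtain
\[
\int|\nabla g|^2+\lambda\int g^2d\nu=\int|\nabla\eta|^2\ph^2+\int\eta^2\ph^2(1-\ph^2)-\int\eta^2\ph\ph'\Delta t .
\]
The first term on the right is at most $C\eps|\Gamma|$. The last is at most $C|\Gamma|/L$ in absolute value, because $\int_0^\infty\ph\ph'\,dt\le1/2$. Inserting this in \eqref{eq:add2} and using $\ell M\le\eps$ proves \eqref{eq:add}.
\end{proof}

\subsection{Removing a particle}\label{sec:remove}

Lemma \ref{lm:remove} does not yield the correct coupling constant. It discards the kinetic energy that the other particles spend on their correlations with the removed one. We recover this energy by removing the correlations together with the particle. For a function $\chi$ of $t$ we define
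\[
\cL\chi=\tfrac12\Delta\chi+\beta\chi'+\chi\beta\Delta t .
\]
By \eqref{eq:beta}, on $\{0<t<L/2\}$ we have
\begin{equation}\label{eq:L}
\tfrac12\Delta\chi+\nabla\cdot(\chi\beta\nabla t)+\chi\beta^2+\chi=\cL\chi+\chi\ph^2 .
\end{equation}
We shall also use that every real vector-valued $H^1$ function $\Xi$ satisfies
\begin{equation}\label{eq:square}
\|\nabla\Xi\|^2\ge\beta\,\nabla t\cdot\nabla\|\Xi\|^2-\beta^2\|\Xi\|^2 ,
\end{equation}
which is the inequality $\|\nabla\Xi-\beta\,\Xi\,\nabla t\|^2\ge0$.

\begin{prop}\label{prop:remove}
Let $\chi\ge0$ be a smooth function of $t$, supported in $\{\eps\le t\le M\}$, with $|\chi^{(j)}|\le C\eps^{-j}$ for $j=0,1,2$. Then
\begin{equation}\label{eq:remove}
\int\chi\,n(n-\ph^2)\le\int n\,\cL\chi+C\eps|\Gamma| .
\end{equation}
\end{prop}

\begin{proof}
We may assume $N\ge1$. For $z\in\Lambda$ with $t(z)\ge3r$, let $\vartheta(x)=\theta_r(x-z)$ and
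\[
\Xi_z=\int\vartheta(x)J(x,\cdot)\Phi(x)\,dx .
\]
This is a symmetric function of $N-1$ particles in the domain of $q_{N-1}$, and it depends smoothly on $z$. Since $0\le\Xi_z\le\int\vartheta(x)\Phi(x)\,dx$, Lemma \ref{lm:bounds} shows that
\begin{equation}\label{eq:Xi}
\|\Xi_z\|,\quad\|\Xi_z[y]\|,\quad\|\Xi_z[y][y']\|\ \le\ C .
\end{equation}

\emph{Step 1: an identity.} We test the eigenvalue equation for $\Phi(x)(Y)$, which is a multiple of $\Psi(x,Y)$, with $\vartheta(x)J(x,Y)\Xi_z(Y)$. In the variable $x$ we move both derivatives onto $\vartheta J$. In the variable $y_j$ we use
\[
\int\nabla_j(J\Xi_z)\cdot\nabla_j\Phi\,dy_j=\int\Big(\nabla_j\Xi_z\cdot\nabla_j(J\Phi)-\Xi_z\Phi\,\Delta_jJ-2\Phi\,\nabla_jJ\cdot\nabla_j\Xi_z\Big)dy_j .
\]
There are no boundary terms, since $\vartheta$ and $\vartheta\nabla_jJ$ vanish when $x$, respectively $y_j$, is near $\Gamma$. By \eqref{eq:f},
\[
\Big(-\Delta_x-\Delta_Y+\sum_jV(x-y_j)\Big)J=S_x-\sum_{j\ne l}\nabla f_j\cdot\nabla f_l\,J^{jl},\qquad S_x=8\pi a\sum_jW(x-y_j)J^j ,
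\]
where $\nabla f_j=(\nabla f)(x-y_j)$. We arrive at
\begin{equation}\label{eq:id}
q_{N-1}(\Xi_z)-E_N\|\Xi_z\|^2-\langle\Xi_z,\Delta_z\Xi_z\rangle+\int\vartheta(x)\langle\Xi_z,S_x\Phi(x)\rangle\,dx=R_1+R_2+R_3 ,
\end{equation}
with
\begin{align*}
R_1&=2\int\nabla\vartheta(x)\cdot\big\langle\Xi_z,(\nabla_xJ)\Phi(x)\big\rangle\,dx,\\
R_2&=\int\vartheta(x)\Big\langle\Xi_z,\sum_{j\ne l}\nabla f_j\cdot\nabla f_l\,J^{jl}\,\Phi(x)\Big\rangle\,dx,\\
R_3&=2\sum_j\int\vartheta(x)\big\langle\nabla_j\Xi_z,(\nabla_jJ)\Phi(x)\big\rangle\,dx .
\end{align*}
By \eqref{eq:chem}, the first two terms in \eqref{eq:id} add up to at least $-\|\Xi_z\|^2$.

\emph{Step 2: the remainders.} Let $h=|\nabla f|/(8\pi a)$, so that $\|h\|_1\le C\ell$. From \eqref{eq:sum}, \eqref{eq:Xi} and $n_2,n_3\le C$ we get
\[
|R_1|\le C\|\nabla\vartheta\|_1\|h\|_1\le C\ell/r,\qquad|R_2|\le C\|h\|_1^2\le C\ell^2 .
\]
In the same way, using $\vartheta\le Cr^{-3}$ and $\ell\le r$,
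\[
|R_3|\le C\iint\vartheta(x)h(x-y)\big\|\nabla_y\Xi_z[y]\big\|\,dx\,dy\le\frac{C\ell}{r^3}\int_{B_{2r}(z)}\big\|\nabla_y\Xi_z[y]\big\|\,dy .
\]
The definition of $\Xi_z$ gives
\[
\big\|\nabla_y\Xi_z[y]\big\|\le\int\vartheta(x)\Big(\|\nabla_y\Phi_2(x,y)\|+C|\nabla f(x-y)|\Big)dx .
\]
By Cauchy--Schwarz, \eqref{eq:kin} and \eqref{eq:fbounds}, the integral of this quantity over $B_{2r}(z)$ is at most $Cr^{-3}(r^6r^4)^{1/2}+Ca\ell\le Cr^2$. Hence $|R_3|\le C\ell/r$. As $\ell=r^2$, all three remainders are bounded by $Cr$.

\emph{Step 3: the interaction.} We introduce
\[
D(z)=\int\vartheta(x)\|\Phi(x)-\Phi(z)\|\,dx,\qquad P(x)=\int w(x-y)\,n_2(x,y)\,dy .
\]
We have $\|(1-J)\Phi(x)\|^2\le\langle\Phi(x),\sum_j(1-f_j)\Phi(x)\rangle\le C\ell^2$. Consequently
\begin{equation}\label{eq:close}
\|\Xi_z-\Phi(z)\|+\int\vartheta(x)\|\Xi_z-\Phi(x)\|\,dx\le C\big(\ell+D(z)\big).
\end{equation}
Let $S^0_x=8\pi a\sum_jW(x-y_j)$. Then $0\le S_x\le S_x^0$ and $S^0_x-S_x\le8\pi a\sum_{j\ne l}W(x-y_j)(1-f_l)$. With \eqref{eq:sum}, Proposition \ref{prop:two} and Lemma \ref{lm:bounds} we find
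\begin{gather*}
\|S_x\Phi(x)\|^2\le C\big(a\|W\|_2^2+\|W\|_1^2\big)\le C,\\
\langle\Phi(x),S_x\Phi(x)\rangle\ge\int W(x-y)\,n_2(x,y)\,dy-C\ell^2\ge P(x)-C\ell .
\end{gather*}
By \eqref{eq:close}, the last term on the left side of \eqref{eq:id} is therefore at least $(\theta_r*P)(z)-C(\ell+D(z))$. With $\tilde n(z)=\|\Xi_z\|^2$, we have shown that
\begin{equation}\label{eq:point}
-\tfrac12\Delta\tilde n+\|\nabla_z\Xi_z\|^2-\tilde n+\theta_r*P\le C(r+D),\qquad|\tilde n-n|\le C(r+D)
\end{equation}
almost everywhere on $\{t\ge3r\}$. The second bound comes from \eqref{eq:Xi} and \eqref{eq:close}.

\emph{Step 4: integration.} The support of $\chi$ lies in $\{t\ge3r\}$. Writing $\Phi(x)-\Phi(z)$ as an integral of $\nabla\Phi$ along a segment and using \eqref{eq:kin}, we get $\int_{\supp\chi}D^2\le Cr^2M|\Gamma|$. Hence
\[
\int_{\supp\chi}(r+D)\le CrM|\Gamma| .
\]
We multiply the first inequality in \eqref{eq:point} by $\chi$, apply \eqref{eq:square}, and integrate by parts using \eqref{eq:L}. Since $|\cL\chi|\le C\eps^{-2}$, the second inequality in \eqref{eq:point} then allows us to replace $\tilde n$ by $n$. This gives
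\begin{equation}\label{eq:almost}
\int\chi\,(\theta_r*P)-\int\chi\ph^2n\le\int n\,\cL\chi+Cr\eps^{-2}M|\Gamma| .
\end{equation}

It remains to bound the first term from below. The variance of $8\pi a\sum_j\theta_{\ell/2}(x_j-z)$ in the state $\Psi$ is nonnegative, so
\[
A(z):=\iint\theta_{\ell/2}(x-z)\,\theta_{\ell/2}(y-z)\,n_2(x,y)\,dx\,dy\ge(\theta_{\ell/2}*n)(z)^2-Ca\ell^{-3}.
\]
Recall that $w=\theta_{\ell/2}*\theta_{\ell/2}$. For $z\in\supp\chi$ and $|x-z|\le\ell/2$ we have $(\theta_r*\chi)(x)\ge\chi(z)-Cr/\eps$. Since $n_2\ge0$ and $A\le C$, it follows that
\[
\int\chi\,(\theta_r*P)=\int(\theta_r*\chi)\,P\ge\int\chi A-Cr\eps^{-1}M|\Gamma| .
\]
Moreover $a\ell^{-3}=\ell$, and \eqref{eq:kin} gives
\[
\int\chi\,|\theta_{\ell/2}*n-n|\le C\ell\int_{t\le2M}|\nabla n|\le C\ell M|\Gamma| .
\]
Thus $\int\chi\,(\theta_r*P)\ge\int\chi n^2-Cr\eps^{-1}M|\Gamma|$. We insert this in \eqref{eq:almost}. Since $r\eps^{-2}M\le\eps$ by \eqref{eq:scales}, we obtain \eqref{eq:remove}.
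\end{proof}

\subsection{Proof of Proposition \ref{prop:profile}}\label{sec:profile}

The bounds \eqref{eq:apriori} follow from Lemma \ref{lm:bounds}, since $|\nabla n|\le C\|\nabla\Phi\|$. To prove \eqref{eq:profile} we write $\eta^2=\chi_1+\chi_2$. Here $\chi_1$ is a smooth cutoff in $t$, equal to one for $t\le\eps$ and to zero for $t\ge2\eps$, chosen so that $\chi_2$ satisfies the assumptions of Proposition \ref{prop:remove}.

In the thin layer where $\chi_1\neq0$ we can drop the interaction. Lemma \ref{lm:remove} with $k=1$ and \eqref{eq:square} give
\[
\int\chi_1\big(\beta\nabla t\cdot\nabla n-\beta^2n-n\big)+\frac12\int\nabla\chi_1\cdot\nabla n+\lambda\int n\,d\nu\le0 .
\]
We integrate by parts. For $\lambda<\infty$ the boundary term is $-\beta(0)\int n\,d\nu$, and it cancels the wall term. For $\lambda=\infty$ we have $n\le Ct^2$ and $\beta\le1/t$, so all integrals converge and there is no boundary term. By \eqref{eq:L} we obtain $-\int\chi_1\ph^2n\le\int n\,\cL\chi_1$. Since $\int\chi_1n^2\le C\eps|\Gamma|$, inequality \eqref{eq:remove} holds for $\chi_1$ too. Adding the inequalities for $\chi_1$ and $\chi_2$, we find
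\[
\int\eta^2n(n-\ph^2)\le\int n\,\cL(\eta^2)+C\eps|\Gamma| .
\]
The function $\frac12\Delta\eta^2+\beta(\eta^2)'$ is supported in $\{M/2\le t\le M\}$ and is bounded by $C\eps^2$. For the last term in $\cL(\eta^2)$ we use $n\beta|\Delta t|\le C\ph\ph'/L$. Hence
\begin{equation}\label{eq:upper}
\int\eta^2n(n-\ph^2)\le C\eps|\Gamma| .
\end{equation}
Subtracting \eqref{eq:add} from \eqref{eq:upper} gives $\int\eta^2(n-\ph^2)^2\le C\eps|\Gamma|$, which implies \eqref{eq:profile}. \qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:TL}}\label{sec:proofs}

We first compute the energy needed to build a wall.

\begin{lemma}\label{lm:wall}
In both cases (a) and (b),
\[
\big|G(\infty)-G(0)-\sigma\,\nu(\Gamma)\big|\le C\eps^{1/8}\sigma|\Gamma| .
\]
\end{lemma}

\begin{proof}
As an infimum of affine functions, $G$ is concave on $[0,\infty)$. It is also nondecreasing, and the variational principle shows that it is continuous at $0$. By compactness of the embeddings of $H^1(\Lambda^N)$ and weak lower semicontinuity, each $E_N$ converges to its value for $\lambda=\infty$ as $\lambda\to\infty$. Only finitely many $N$ matter, by \eqref{eq:stab}, so $G(\lambda)\to G(\infty)$. Wherever $G$ is differentiable, $G'(\lambda)=(8\pi a)^{-1}\int n\,d\nu$ for any ground state. Writing $n_\lambda$ for the function $n$ of such a state, we have
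\begin{equation}\label{eq:FH}
G(\infty)-G(0)=\frac1{8\pi a}\int_0^\infty d\lambda\int n_\lambda\,d\nu .
\end{equation}
For $0<s\le1$, integration along normals and Proposition \ref{prop:profile} give
\[
\int\big|n_\lambda-\ph_\lambda(0)^2\big|\,d\nu\le C\int_{t\le s}\Big(s^{-1}|n_\lambda-\ph_\lambda^2|+|\nabla(n_\lambda-\ph_\lambda^2)|\Big)\le C\big((\eps/s)^{1/2}+s^{1/2}\big)|\Gamma| .
\]
We choose $s=\eps^{1/2}$. By \eqref{eq:apriori} and \eqref{eq:phibounds}, the left side is also at most $C\lambda^{-2}|\Gamma|$. Since $\int_0^\infty\min\{\eps^{1/4},\lambda^{-2}\}\,d\lambda=2\eps^{1/8}$, we may replace $n_\lambda$ by $\ph_\lambda(0)^2$ in \eqref{eq:FH}, with the stated error. Finally, by \eqref{eq:phi}, $u=\ph_\lambda(0)$ satisfies $\sqrt2\,\lambda=u^{-1}-u$. Therefore
\[
\int_0^\infty\ph_\lambda(0)^2\,d\lambda=\frac1{\sqrt2}\int_0^1(1+u^2)\,du=\frac{2\sqrt2}3=8\pi a\,\sigma .\qedhere
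\]
\end{proof}

Let $-p_\T|\T|$ be the ground state energy $\min_N(E_N-N)$ of the torus without a wall. By \eqref{eq:stab}, $0\le p_\T\le C/a$. We omit the argument $\mu=1$ from $G^\Dir$ and $G^\Neu$.

\begin{lemma}\label{lm:avg}
For every $L$-regular $\Lambda\subset\T$ we have $G^\Neu(\Lambda)\le-p_\T|\Lambda|$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a ground state on the torus without a wall, and let $\chi_y$ be the indicator function of $\Lambda+y$. Decompose $\T^N$ according to the set of particles that lie in $\Lambda+y$. Neumann bracketing gives
\[
G^\Neu(\Lambda)\le\int_{\T^N}\Big(\sum_j\chi_y(x_j)\big(|\nabla_j\Psi|^2-\Psi^2\big)+\sum_{i<j}\chi_y(x_i)\chi_y(x_j)V(x_i-x_j)\Psi^2\Big).
\]
Since $V\ge0$, we may replace $\chi_y(x_j)$ by one in the last sum. The average over $y\in\T$ of the right side is then $(E_N-N)|\Lambda|/|\T|=-p_\T|\Lambda|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
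We work in the units of Section \ref{sec:wall}, and assume first that $V$ is bounded. The density of a ground state $\Psi$ is that of the ground state $|\Psi|$. Hence \eqref{eq:mainP} is \eqref{eq:profile}, in case (a) with $\lambda=\infty$.

We embed $\Omega$ in a torus $\T$ whose side is much larger than the diameter of $\Omega$. Let $\delta$ stand for any quantity bounded in absolute value by $C\eps^{1/8}\sigma|\partial\Omega|$. Lemma \ref{lm:wall} in case (a) and Lemma \ref{lm:avg} give
\begin{equation}\label{eq:up}
G^\Dir(\Omega)=G^\Neu(\Omega)+\sigma|\partial\Omega|+\delta,\qquad G^\Neu(\Omega)\le-p_\T|\Omega| .
\end{equation}
For the lower bound we consider $\Omega'=\{x\in\T:\dist(x,\Omega)>\kappa a\}$. This set is $L/2$-regular, and
\[
|\partial\Omega'|\le(1+Ca)|\partial\Omega|,\qquad|\Omega'|\ge|\T|-|\Omega|-Ca|\partial\Omega| .
\]
We apply the same two lemmas to $\Omega'$. Since $ap_\T|\partial\Omega|\le Ca\sigma|\partial\Omega|$, we get
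\begin{equation}\label{eq:out}
G^\Dir(\Omega')\le-p_\T\big(|\T|-|\Omega|\big)+\sigma|\partial\Omega|+\delta .
\end{equation}
Particles in $\Omega$ do not interact with particles in $\Omega'$. The product of Dirichlet ground states of the two sets is thus a trial state for case (b), with $\Gamma=\partial\Omega$ and $\lambda=\infty$. By Lemma \ref{lm:wall} in that case,
\begin{equation}\label{eq:glue}
G^\Dir(\Omega)+G^\Dir(\Omega')\ge G(\infty)=-p_\T|\T|+2\sigma|\partial\Omega|+\delta .
\end{equation}
Subtracting \eqref{eq:out} from \eqref{eq:glue} gives $G^\Dir(\Omega)\ge-p_\T|\Omega|+\sigma|\partial\Omega|+\delta$. Together with \eqref{eq:up}, this proves \eqref{eq:mainD} and \eqref{eq:mainN} with $p_\T$ in place of $p$, for every sufficiently large torus.

For unbounded $V$ we apply these bounds to $V_m=\min\{V,m\}$, keeping $\Omega$ and $\T$ fixed. By compactness and Fatou's lemma, the scattering length and each $N$-particle energy increase to those of $V$ as $m\to\infty$. For large $m$ the assumptions hold with $2\kappa$ in place of $\kappa$. By \eqref{eq:stab}, only finitely many $N$ matter, uniformly in $m$. The bounds therefore pass to the limit.

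It remains to let the torus grow. If $\Omega$ is a ball of radius $L$, our bounds show that $|p_\T+G^\Dir(\Omega)/|\Omega||\le C\sigma/L$ for all large tori. Since $L$ can be arbitrarily large, $p_\T$ converges as the side of $\T$ tends to infinity. Thus \eqref{eq:mainD} and \eqref{eq:mainN} hold with this limit in place of $p$. Applying them to the dilates of a smooth set and dividing by the volume identifies the limit with the pressure in \eqref{eq:G}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:TL}]
If $\Omega$ has a smooth boundary, then $s\Omega$ is $c_\Omega s$-regular for some $c_\Omega>0$. The claim follows from \eqref{eq:mainD}, because $\eps^{1/8}\to(8\pi\rho\fa^3)^{1/512}$ as $s\to\infty$.

Let now $\Omega$ be a cube. We modify $s\Omega$ within distance $s^{1/4}$ of its edges, using a fixed smooth shape dilated by $s^{1/4}$. Rounding off the edges and corners gives a set $\Omega_-\subset s\Omega$, and covering them with a smooth ridge gives a set $\Omega_+\supset s\Omega$. Both sets are $cs^{1/4}$-regular. Their volumes differ from $|s\Omega|$ by $O(s^{3/2})$, and their surface areas differ from $|\partial(s\Omega)|$ by $O(s^{5/4})$. The Dirichlet energy is monotone in the domain, so
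\[
G^\Dir(\mu,\Omega_+)\le G^\Dir(\mu,s\Omega)\le G^\Dir(\mu,\Omega_-).
\]
We apply \eqref{eq:mainD} to $\Omega_\pm$ and let $s\to\infty$.
\end{proof}

\appendix

\section{The two-body problem with Neumann boundary conditions}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:two}]
For part i) we use Dyson's lemma in the form of \cite[Lemma 2.5]{LSSY}. Let $B$ be star-shaped with respect to the origin. Let $U\ge0$ be radial, vanish for $|x|<\kappa a$, and satisfy $\int_{\R^3}U\le4\pi$. Then
\[
\int_B\Big(|\nabla\psi|^2+\frac12V|\psi|^2\Big)\ge a\int_BU|\psi|^2 .
\]
We apply this in the variable $x$, for fixed $y\in Q$. We take $U=(2s^3)^{-1}$ on $\{\kappa a\le|x|\le\sqrt3s\}$ and $U=0$ elsewhere. If $\cE$ is the left side of the inequality in i), we obtain
\[
\cE\ge\frac a{2s^3}\int_S|\psi|^2,\qquad S=\{(x,y)\in Q\times Q:|x-y|\ge\kappa a\}.
\]
Since $s\ge8\kappa a$, we have $|S|\ge s^6/2$. Let $\bar\psi$ be the mean of $\psi$. The Poincar\'e inequality gives $\|\psi-\bar\psi\|^2\le(s/\pi)^2\cE$. Moreover $|\bar\psi|^2|S|\le2\int_S|\psi|^2+2\|\psi-\bar\psi\|^2$. Therefore
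\[
\|\psi\|^2=|\bar\psi|^2s^6+\|\psi-\bar\psi\|^2\le4\int_S|\psi|^2+5\|\psi-\bar\psi\|^2\le\Big(\frac{8s^3}a+s^2\Big)\cE\le\frac{9s^3}a\,\cE .
\]

For part ii), let $f_0$ be the minimizer in \eqref{eq:a} for the rescaled potential. It is radial and nonnegative, solves $(-2\Delta+V)f_0=0$, and equals $1-a/|x|$ for $|x|\ge\kappa a$; see \cite[Appendix C]{LSSY}. The radial equation shows that $|x|^2f_0'$ increases from $0$ to $a$. It also shows that $f_0\in W^{2,\infty}$, because $V$ is bounded.

Let $\omega$ be the restriction of $w$ to $\{|x|>\kappa a\}$, normalized to have integral one. Then $\omega\le C\ell^{-3}$ and $\|\omega-w\|_1\le C(a/\ell)^3$. Put
\[
U=a\,\omega*|\cdot|^{-1},\qquad\gamma=U(0),
\]
so that $0\le\gamma\le Ca/\ell$. We have $-\Delta U=4\pi a\,\omega$ and $U\in W^{2,\infty}$. By Newton's theorem, $U=\gamma$ for $|x|\le\kappa a$, $U=a/|x|$ for $|x|\ge\ell$, and $-a/|x|^2\le U'\le0$. We define
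\[
f=\frac{f_0+U-\gamma}{1-\gamma},\qquad W=\frac\omega{1-\gamma}.
\]
Then $f=1$ for $|x|\ge\ell$. Since $V(U-\gamma)=0$ and $a/\ell\le\ell$, we obtain \eqref{eq:f}. Furthermore $f(0)\ge0$ and $0\le f'\le2a/|x|^2$. Hence $0\le f\le1$ and $1-f\le2a/|x|$, and the first two bounds in \eqref{eq:fbounds} follow. For the last one we multiply the equation in \eqref{eq:f} by $f$ and integrate:
\[
\int_{\R^3}\big(2|\nabla f|^2+Vf^2\big)=8\pi a\int_{\R^3}Wf\le\frac{8\pi a}{1-\gamma}.\qedhere
\]
\end{proof}

\end{document}
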